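\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage{enumerate}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem*{theoremN}{Theorem}
\theoremstyle{definition}
\newtheorem{construction}[lemma]{Construction}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand\bC{{\mathbb C}}
\newcommand\bE{{\mathbb E}}
\newcommand\bF{{\mathbb F}}
\newcommand\bP{{\mathbb P}}
\newcommand\bZ{{\mathbb Z}}
\newcommand\cA{{\mathcal A}}
\newcommand\cH{{\mathcal H}}
\newcommand\wa{{\mathbf a}}
\newcommand\wb{{\mathbf b}}
\newcommand\wu{{\mathbf u}}
\newcommand\ww{{\mathbf w}}
\DeclareMathOperator{\id}{id}

\title{Unitary non-degeneracy of free constructions\\ and a problem of Kechris}
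\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that every Hausdorff topological group is a quotient of a subgroup of the unitary group of a Hilbert space, through a morphism with a continuous section. We deduce that (a) every Polish group is a quotient of a closed subgroup of $U(\ell^2)$, which answers a question of Kechris; (b) $U(\ell^2)$ induces a universal orbit equivalence relation; (c) the free topological group on any Tychonoff space embeds topologically in a unitary group; and (d) so does the amalgamated free product of an arbitrary family of compact-group embeddings $H\le G_i$, equipped with its final topology. We also show that finite-dimensional unitary representations separate the points of such a product exactly when the $G_i$ embed in one compact group compatibly over $H$.
\end{abstract}

\tableofcontents

\section*{Introduction}

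How much of a free construction on topological groups can be recovered from its unitary representations? Consider first a family of embeddings $H\le G_i$ of compact groups, and let $\Gamma=\coprod_H G_i$ be its group-theoretic {\it multi-pushout}, or amalgamated free product. The {\it final topology} on $\Gamma$ is the finest group topology for which all maps $G_i\to\Gamma$ are continuous.

When $H$ is trivial, Hulanicki \cite{hul} showed that continuous finite-dimensional unitary representations separate the points of $\Gamma$. Chirvasitu \cite{chi} calls a family with this property {\it algebraically sound}, and exhibits two ways in which finite-dimensional representations lose information. They may all annihilate $H$ \cite[Example 2.2]{chi}. And even for trivial $H$, the {\it Bohr topology} they induce is in general strictly coarser than the final one \cite[\S 2.3]{chi}.

Both defects disappear once the dimension is allowed to be infinite. Equip the unitary group $U(\cH)$ of a Hilbert space with the strong operator topology, and call a topological group {\it unitarily representable} if it is topologically isomorphic to a subgroup of some $U(\cH)$. Theorem \ref{th:push} reads:

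\begin{theoremN}
The multi-pushout of any family of compact-group embeddings is unitarily representable in its final topology.
\end{theoremN}

Separating points is the easy part of this statement. Recovering the topology leads to an older question, which makes no reference to compactness: is the {\it free topological group} $F(X)$ on a Tychonoff space unitarily representable \cite{pes,usp}? For free {\it abelian} topological groups the answer is affirmative, by Galindo \cite{gal} for compact $X$ and by Uspenskij \cite{usp} in general. Corollary \ref{cor:free} settles the non-abelian case:

\begin{theoremN}
The free topological group $F(X)$ is unitarily representable for every Tychonoff space $X$.
\end{theoremN}

Much of the interest in that question comes from a problem of Kechris (see \cite{gp,pes}): is every Polish group a topological quotient of a closed subgroup of $U(\ell^2)$? Subgroups alone do not suffice. For instance, the group of increasing homeomorphisms of $[0,1]$ has no non-trivial continuous unitary representations \cite{meg}. Gao and Pestov \cite{gp} solved the problem for abelian groups, and we know of no earlier solution in general. Our main result (Theorem \ref{th:cover}) provides one, and the two preceding theorems are deduced from it.

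\begin{theoremN}
For every Hausdorff topological group $G$ there are a subgroup $\widetilde G\le U(\cH)$ and a continuous open surjective morphism $\widetilde G\to G$ admitting a continuous section. If $G$ is Polish, then $\widetilde G$ can be chosen to be a closed subgroup of $U(\ell^2)$.
\end{theoremN}

A standard induction argument turns this into a statement on the complexity of classification problems (Corollary \ref{cor:oer}), obtained for abelian groups in \cite{gp}.

\begin{theoremN}
The orbit equivalence relation of any continuous action of a Polish group on a Polish space is Borel reducible to that of a continuous action of $U(\ell^2)$ on a Polish space.
\end{theoremN}

To prove the main result we measure a word in the elements of $G$ by how much of it survives a random cancellation procedure, carried out at infinitely many scales. Conjugation in $G$ need not be equicontinuous, so whether two letters may cancel has to depend on the subword between them. That subword is measured by a function of the very kind being constructed, at a higher precision. The heart of the proof is to arrange this recursion so that continuity survives in the limit.

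Several ingredients are borrowed. Estimating words through non-crossing cancellation patterns goes back to Graev \cite{gra}; Ding and Gao \cite{dg} adapted it to metrics that are not bi-invariant, and Ding \cite{ding} went on to construct a Polish group having all others as quotients. Partitions of unity are used for the abelian problem in \cite{usp}. We rely on Haagerup's theorem on word length \cite{haa} and on the random rounding of Hilbert space from \cite{diim}, and Lemma \ref{le:magnus} is a non-commutative version of the Magnus embedding \cite{mag}. The passage to multi-pushouts uses a measurable form of Neumann's permutational product \cite{neu}.

Finally, we return to finite dimensions. A family $H\le G_i$ is {\it coherently embeddable} if the $G_i$ have embeddings into one compact group that agree on $H$. This is equivalent to algebraic soundness for normal embeddings by \cite[\S 2.2]{chi}. A device of Douba and Tsouvalas \cite{dt} removes the normality assumption (Theorem \ref{th:sound}):

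\begin{theoremN}
A family of compact-group embeddings is algebraically sound if and only if it is coherently embeddable.
\end{theoremN}

\section{Preliminaries}\label{se:prel}

Our reference for topological groups is \cite{at}. Compact groups are always Hausdorff. A {\it section} of a morphism is a right inverse, not required to be multiplicative.

A {\it seminorm} on a group $G$ is a function $d:G\to[0,\infty)$ with
\[
d(1)=0,\qquad d(x^{-1})=d(x),\qquad d(xy)\le d(x)+d(y).
\]
Every identity neighborhood in a topological group contains $\{d\le 1\}$ for some continuous seminorm $d$ \cite[\S 3.3]{at}.

A seminorm $\psi$ is {\it of negative type} if $\sum_{a,b}c_ac_b\,\psi(g_a^{-1}g_b)\le 0$ for all finite families of elements $g_a$ and real numbers $c_a$ with $\sum c_a=0$. Such seminorms are stable under sums, averages, finite pointwise limits and pullbacks along morphisms. We use two facts about them.
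\begin{itemize}
\item The reduced word length $|\cdot|$ on a free group is of negative type \cite{haa}.
\item If $\psi$ is of negative type, there is an orthogonal representation $\rho$ on a real Hilbert space, with a cyclic unit vector $\eta$, such that $\langle\rho(g)\eta,\eta\rangle=e^{-\psi(g)}$. This is Schoenberg's theorem followed by the GNS construction \cite[Appendix C]{bhv}. We call $(\rho,\eta)$ the {\it representation attached to $\psi$}. It satisfies
\begin{equation}\label{eq:gns}
\|\rho(g)\eta-\eta\|^2=2\left(1-e^{-\psi(g)}\right)\le 2\psi(g).
\end{equation}
\end{itemize}

Two kinds of free group appear below.
\begin{itemize}
\item For a pointed set $(X,*)$, the abstract group $\bF(X)$ has generators $[x]$, $x\in X$, and the single relation $[*]=1$. It is free on $X\setminus\{*\}$. Groups, including $\bZ$ and Hilbert spaces, are pointed by their neutral elements.
\item For a Tychonoff space $X$, the free topological group $F(X)$ is Hausdorff and algebraically free on its subspace $X$. Every continuous map from $X$ to a Hausdorff topological group extends to a continuous morphism on $F(X)$ \cite[\S 7.1]{at}.
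\end{itemize}

Lastly, we need Stone's paracompactness theorem \cite{sto} in the following form. For a pseudometric space $X$ and $\delta>0$ there is a locally finite continuous partition of unity $(f_s)_{s\in X}$ such that $f_s$ vanishes outside the $\delta$-ball around $s$.

\section{Topological groups as quotients of groups of unitaries}\label{se:main}

The main result will follow from a statement about a single identity neighborhood.

\begin{theorem}\label{th:local}
Let $V$ be an identity neighborhood in a topological group $G$. There are a Hilbert space $\cH$, a unit vector $\eta\in\cH$ and a continuous map $\sigma:G\to U(\cH)$ such that
\begin{equation}\label{eq:local}
\left\|\sigma(x_1)^{e_1}\cdots\sigma(x_n)^{e_n}\eta-\eta\right\|<\tfrac12
\quad\Longrightarrow\quad
x_1^{e_1}\cdots x_n^{e_n}\in V
\end{equation}
for all $n$, all $x_i\in G$ and all signs $e_i=\pm1$. If $G$ is separable, $\cH$ can be chosen separable.
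\end{theorem}

The proof comes at the end of \S\ref{subse:rec}, after some preparation.

\subsection{Random cancellation}\label{subse:rand}

Let $\cH$ be a real Hilbert space and $E\le\cH$ a finite-dimensional subspace. Take a standard Gaussian vector $\gamma$ in $E$ and an independent random number $t$, uniform in $[0,1)$, and set
\[
\kappa(\xi):=\left\lfloor\langle\gamma,\xi\rangle+t\right\rfloor\in\bZ,\qquad \xi\in E.
\]
The joint law of finitely many $\kappa(\xi_i)$ depends only on the inner products of the $\xi_i$, so the choice of an $E$ containing them is immaterial. Conditionally on $\gamma$, the probability that $\kappa(\xi)\ne\kappa(\xi')$ is $\min(1,|\langle\gamma,\xi-\xi'\rangle|)$. The variable $\langle\gamma,\xi-\xi'\rangle$ is centered Gaussian with standard deviation $\|\xi-\xi'\|$, so
\begin{equation}\label{eq:hash}
\bP\big(\kappa(\xi)\ne\kappa(\xi')\big)\le\|\xi-\xi'\|,
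\qquad
\bP\big(\kappa(\xi)=\kappa(\xi')\big)\le\frac1{\|\xi-\xi'\|}.
\end{equation}

Because $\kappa(0)=0$, we obtain a random morphism $\kappa:\bF(E)\to\bF(\bZ)$. Define
\[
L(w):=\bE\,|\kappa(w)|,\qquad w\in\bF(\cH).
\]
On each $\bF(E)$ this is an average of pullbacks of word length. Hence $L$ is a seminorm of negative type on $\bF(\cH)$. It is invariant under the orthogonal group $O(\cH)$, and $L([\xi])\le1$.

Letters that are far apart can cancel under $\kappa$ by accident, and a long word offers many opportunities for this. The next lemma deals with such accidents by using all of the scales
\[
\lambda_J:=\prod_{j=0}^J2^{4j+6},\qquad J\ge0,
\]
together. Its bounds do not depend on the length of the word. A partition of $\{1,\dots,n\}$ into singletons and pairs is {\it non-crossing} if it has no two pairs $\{i,i'\}$, $\{k,k'\}$ with $i<k<i'<k'$.

\begin{lemma}\label{le:cancel}
Let $e_1,\dots,e_n$ be signs. For each $j\ge0$ let $\xi_{1,j},\dots,\xi_{n,j}$ be vectors of norm $\le1$ in a real Hilbert space $\cH_j$, and put
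\[
\zeta_{i,J}:=\lambda_J\,(\xi_{i,0},\dots,\xi_{i,J})\in\cH_0\oplus\dots\oplus\cH_J.
\]
Assume that
\[
L\big([\zeta_{1,J}]^{e_1}\cdots[\zeta_{n,J}]^{e_n}\big)\le2^{J-2}\quad\text{for all }J\ge0.
\]
Then $\{1,\dots,n\}$ has a non-crossing partition into singletons and pairs, each assigned a level $J\ge0$, such that
\begin{enumerate}[(a)]
\item at most $2^{J+1}$ parts have level $J$;
\item a singleton $\{i\}$ of level $J$ satisfies $\|\xi_{i,J}\|<1$;
\item a pair $\{i,i'\}$ of level $J$ satisfies $e_i=-e_{i'}$ and $\langle\xi_{i,J},\xi_{i',J}\rangle\ge\frac78$.
\end{enumerate}
\end{lemma}
\begin{proof}
Set $R_J:=2^{2J+3}$. A {\it $J$-move} on a set $I\subseteq\{1,\dots,n\}$ removes either
\begin{itemize}
\item one index $i$ with $\|\zeta_{i,J}\|\le R_J$;
\item or two indices $i,i'$, consecutive in $I$, with $e_i=-e_{i'}$ and $\|\zeta_{i,J}-\zeta_{i',J}\|\le R_J$.
\end{itemize}
Choose $J_0$ with $n<2^{J_0}$. By downward induction we construct sets
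\[
\{1,\dots,n\}=I_{J_0}\supseteq I_{J_0-1}\supseteq\dots\supseteq I_0,\qquad |I_J|<2^J,
\]
with $I_J$ obtained from $I_{J+1}$ by a sequence of $J$-moves.

Suppose that $I_{J+1}$ and all the moves leading to it have been fixed. Put $\kappa_i:=\kappa(\zeta_{i,J})$ and consider three events.
\begin{enumerate}[(1)]
\item The element $[\kappa_1]^{e_1}\cdots[\kappa_n]^{e_n}$ has reduced length $\ge2^J$. By Markov's inequality this has probability $\le\frac14$.

\item Among $0$ and the $\zeta_{i,J}$, $i\in I_{J+1}$, two vectors at distance $>R_J$ have the same image under $\kappa$. There are at most $2^{J+1}$ vectors, hence at most $2^{2J+1}$ pairs. By \eqref{eq:hash} the probability is $\le2^{2J+1}/R_J=\frac14$.

\item One of the earlier moves removed a single index with $\kappa_i\ne0$, or two indices with $\kappa_i\ne\kappa_{i'}$. For $J'>J$ there were at most $2^{J'+1}$ $J'$-moves. Moreover, the $\zeta_{i,J}$ are obtained from the $\zeta_{i,J'}$ by an orthogonal projection followed by scaling by $\lambda_J/\lambda_{J'}\le2^{-4J'-6}$. By \eqref{eq:hash} the probability is at most
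\[
\sum_{J'\ge1}2^{J'+1}\cdot2^{2J'+3}\cdot2^{-4J'-6}=\tfrac14.
\]
\end{enumerate}
Fix an outcome in which none of the three occurs. Since (3) fails, the product of the $[\kappa_i]^{e_i}$ over $I_{J+1}$ equals the full product. Since (1) fails, that element has length $<2^J$. Bring the product over $I_{J+1}$ to reduced form, by deleting the letters with $\kappa_i=0$ and then cancelling adjacent inverse letters. Since (2) fails, each step is a $J$-move. Let $I_J$ consist of the surviving indices. This completes the induction.

The set $I_0$ is empty, so the moves partition $\{1,\dots,n\}$ into singletons and pairs. The partition is non-crossing, because a pair is removed only after everything between its members. Give level $J$ to the parts removed in passing from $I_{J+1}$ to $I_J$.

We have $R_J/\lambda_J\le\frac18$. Thus singletons of level $J$ satisfy $\|\xi_{i,J}\|\le\frac18$, and pairs of level $J$ satisfy $\|\xi_{i,J}-\xi_{i',J}\|\le\frac18$. If one of the two vectors of a pair has norm $1$, this gives (c). Otherwise, split the pair into two singletons of level $J$; both satisfy (b). The parts of level $J$ remain disjoint subsets of $I_{J+1}$, whence (a).
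\end{proof}

\subsection{A recursive family of seminorms}\label{subse:rec}

Fix a topological group $G$. Write $\bF:=\bF(G)$, and let $\pi:\bF\to G$ be the morphism $[x]\mapsto x$. A {\it word} is a formal expression
\[
\ww=[x_1]^{e_1}\cdots[x_n]^{e_n},\qquad x_i\in G,\quad e_i=\pm1,
\]
in which $x_i=1$ is allowed. We use the same symbol for the element of $\bF$ it represents. The {\it base} $g_i\in\bF$ of the $i$-th letter is the product of the first $i-1$ letters if $e_i=1$, and of the first $i$ letters if $e_i=-1$. If $i<i'$ carry opposite signs and $\wu$ is the subword strictly between them, then
\begin{equation}\label{eq:bases}
g_i^{-1}g_{i'}=
\begin{cases}
[x_i]\,\wu\,[x_{i'}]^{-1}&\text{if }e_i=1,\\
\wu&\text{if }e_i=-1.
\end{cases}
\end{equation}

\begin{lemma}\label{le:magnus}
Let $\rho$ be an orthogonal representation of $\bF$ on $\cH$, and $v:G\to\cH$ a map with $v(1)=0$. Then
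\[
L_{\rho,v}(\ww):=L\big([\rho(g_1)v(x_1)]^{e_1}\cdots[\rho(g_n)v(x_n)]^{e_n}\big)
\]
is a well-defined seminorm of negative type on $\bF$, bounded by $n$ on words with $n$ letters.
\end{lemma}
\begin{proof}
Consider the morphism
\[
\bF\to\bF(\cH)\rtimes O(\cH),\qquad [x]\mapsto\big([v(x)],\rho([x])\big),
\]
and let $c(w)\in\bF(\cH)$ be the first component of the image of $w$. The product in the statement is $c(\ww)$. Since $c(w^{-1}w')=\rho(w)^{-1}\big(c(w)^{-1}c(w')\big)$ and $L$ is $O(\cH)$-invariant,
\[
L_{\rho,v}(w^{-1}w')=L\big(c(w)^{-1}c(w')\big).
\]
All of the claims now follow from the corresponding properties of $L$.
\end{proof}

A word is {\it alternating} if its signs alternate. By inserting letters $[1]^{\pm1}$ we can represent any element of $\bF$ by an alternating word, with prescribed last sign. An alternating word is {\it balanced} if it is a (possibly empty) concatenation of words $[x][y]^{-1}$. For an alternating $\ww$, the right-hand side of \eqref{eq:bases} is balanced in both cases.

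For $s\in G$, let $\ww^s$ be the word obtained from $\ww$ by replacing each $x_i$ with $x_is^{-1}$. The endomorphism $\theta_s$ of $\bF$ given by $[x]\mapsto[xs^{-1}][s^{-1}]^{-1}$ satisfies
\begin{equation}\label{eq:theta}
\pi\circ\theta_s=\pi,\qquad\text{and}\qquad\theta_s(\ww)=\ww^s\ \text{ for balanced }\ww.
\end{equation}
Its role is to make the letters near $s$ small, while changing neither the value of a balanced word in $G$ nor the number of its letters.

We next fix some numerical data. Set $\varepsilon_j:=4^{-j-1}$ and
\[
\omega(t):=\sum_{J\ge0}2^{1-J}\min\Big(1,\ \lambda_J\sqrt{2(J+1)t}\Big),\qquad t\ge0.
\]
The function $\omega$ is continuous and non-decreasing, and $\omega(0)=0$. Writing $\omega^{\circ l}$ for its iterates, we can therefore choose integers $K_m\ge5$, for $m\ge0$, such that
\begin{equation}\label{eq:km}
\omega^{\circ l}\big(2^{1-K_m}\big)\le2^{-m}\quad\text{for }1\le l\le m+1.
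\end{equation}

\begin{construction}\label{con:psi}
We define seminorms of negative type $\psi^r_{d,m}$ on $\bF$, indexed by continuous seminorms $d$ on $G$ and integers $m,r\ge0$.

First come the data that do {\it not} depend on $r$. Given $(d,m)$, and for $j\ge0$ and $s\in G$, define a cutoff function and a new continuous seminorm on $G$ by
\[
\chi_j(x):=\min\left(1,\max\left(0,\frac{2d(x)}{\varepsilon_j}-1\right)\right),
\qquad
d_{j,s}(x):=\frac2{\varepsilon_j}\big(d(x)+d(s^{-1}xs)\big).
\]
Thus $\chi_j(x)=0$ if $d(x)\le\varepsilon_j/2$, and $\chi_j(x)=1$ if $d(x)\ge\varepsilon_j$. The function
\[
(x,s)\longmapsto d_{j,s}(xs^{-1})=\frac2{\varepsilon_j}\big(d(xs^{-1})+d(s^{-1}x)\big)
\]
is a continuous pseudometric on $G$. We can thus fix a locally finite continuous partition of unity $(f_{j,s})_{s\in G}$ on $G$ with
\begin{equation}\label{eq:pou}
f_{j,s}(x)>0\quad\Longrightarrow\quad d_{j,s}(xs^{-1})\le\tfrac12\varepsilon_{K_m}.
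\end{equation}
The dependence of $\chi_j$ and $f_{j,s}$ on $(d,m)$ is left implicit.

We now proceed by recursion on $r$, for all $(d,m)$ at once, starting with $\psi^0_{d,m}:=0$. Suppose that all the $\psi^r$ are defined, and fix $(d,m)$. Let $(\rho_{j,s},\eta_{j,s})$ be the representation of $\bF$ attached to $\psi^r_{d_{j,s},m+1}\circ\theta_s$, and put
\[
\rho_j:=\bigoplus_{s\in G}\rho_{j,s},
\qquad
v_j(x):=\chi_j(x)\Big(\sqrt{f_{j,s}(x)}\ \eta_{j,s}\Big)_{s\in G}.
\]
We have $\|v_j(x)\|=\chi_j(x)$, and in particular $v_j(1)=0$. Finally, using Lemma \ref{le:magnus}, set
\begin{equation}\label{eq:psi}
\psi^{r+1}_{d,m}:=\sum_{J\ge0}2^{-J}L_J,
\qquad
L_J:=L_{\rho_0\oplus\dots\oplus\rho_J,\ \lambda_J(v_0,\dots,v_J)}.
\end{equation}
On words with $n$ letters the series converges, with sum at most $2n$.
\end{construction}

In the notation of Lemma \ref{le:cancel}, we have $L_J(\ww)=L\big([\zeta_{1,J}]^{e_1}\cdots[\zeta_{n,J}]^{e_n}\big)$ for the vectors
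\begin{equation}\label{eq:xi}
\xi_{i,j}:=\rho_j(g_i)v_j(x_i).
\end{equation}
If $d(x)\le\varepsilon_K/2$ then $v_0(x)=\dots=v_K(x)=0$, so the terms $J\le K$ of \eqref{eq:psi} vanish at $[x]$. Hence, for all $d$, $m$ and $r$,
\begin{equation}\label{eq:tiny}
d(x)\le\tfrac12\varepsilon_K\quad\Longrightarrow\quad\psi^r_{d,m}([x])\le2^{-K}.
\end{equation}

We need two properties of these seminorms. The first is that $\psi^r_{d,m}$ controls $d\circ\pi$ on words of length up to $r$.

\begin{proposition}\label{pr:control}
If $\ww$ is an alternating word with at most $r$ letters and $\psi^r_{d,m}(\ww)\le\frac14$, then $d(\pi(\ww))\le1$.
\end{proposition}
\begin{proof}
We use induction on $r$, for all $(d,m)$ at once. The case $r=0$ is trivial. Suppose that $\ww$ has $n\le r+1$ letters and $\psi^{r+1}_{d,m}(\ww)\le\frac14$. Then $L_J(\ww)\le2^{J-2}$ for every $J$, so Lemma \ref{le:cancel} applies to the vectors \eqref{eq:xi}. We examine the parts of the resulting partition.

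\begin{enumerate}[(I)]
\item {\bf Singletons.} If $\{i\}$ has level $J$ then $\chi_J(x_i)=\|\xi_{i,J}\|<1$. Therefore $d(x_i)\le\varepsilon_J$.

\item {\bf Pairs.} Let $i<i'$ form a pair of level $J$, let $\wu$ be the subword strictly between them, and put
\[
b:=x_i^{e_i}\,\pi(\wu)\,x_{i'}^{e_{i'}}.
\]
We show that $d(b)\le\varepsilon_J$. Abbreviating $\psi_s:=\psi^r_{d_{J,s},m+1}$, we have
\[
\tfrac78\le\langle\xi_{i,J},\xi_{i',J}\rangle
=\chi_J(x_i)\chi_J(x_{i'})\sum_s\sqrt{f_{J,s}(x_i)f_{J,s}(x_{i'})}\ e^{-\psi_s(\theta_s(g_i^{-1}g_{i'}))}.
\]
The sum is finite, and the square roots add up to at most $1$ by Cauchy--Schwarz. So there is an $s$ with $f_{J,s}(x_i)>0$, $f_{J,s}(x_{i'})>0$ and
\[
\psi_s\big(\theta_s(g_i^{-1}g_{i'})\big)\le\log\tfrac87<\tfrac17.
\]
By \eqref{eq:bases} and \eqref{eq:theta}, the element $\theta_s(g_i^{-1}g_{i'})$ equals $[x_is^{-1}]\,\wu^s\,[x_{i'}s^{-1}]^{-1}$ if $e_i=1$, and $\wu^s$ if $e_i=-1$. By \eqref{eq:pou} and \eqref{eq:tiny}, $\psi_s$ is at most $2^{-K_m}\le\frac1{32}$ on each of $[x_is^{-1}]$ and $[x_{i'}s^{-1}]$. In either case, then,
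\[
\psi_s(\wu^s)\le\tfrac17+\tfrac2{32}<\tfrac14.
\]
The word $\wu^s$ is alternating and has at most $r$ letters, so the induction hypothesis gives $d_{J,s}(z)\le1$ for $z:=\pi(\wu^s)$. Together with \eqref{eq:pou}, this yields
\[
d(z)+d(s^{-1}zs)\le\tfrac12\varepsilon_J,
\qquad
d(xs^{-1})+d(s^{-1}x)\le\tfrac14\varepsilon_J\quad\text{for }x\in\{x_i,x_{i'}\}.
\]
On the other hand, $\pi\circ\theta_s=\pi$ shows that
\[
b=
\begin{cases}
(x_is^{-1})\,z\,(x_{i'}s^{-1})^{-1}&\text{if }e_i=1,\\
(s^{-1}x_i)^{-1}\,(s^{-1}zs)\,(s^{-1}x_{i'})&\text{if }e_i=-1.
\end{cases}
\]
In both cases $d(b)\le\varepsilon_J$.

\item {\bf Conclusion.} The partition is non-crossing, so $\{1,\dots,n\}$ is a disjoint union of intervals, each of which is a singleton part or is spanned by a pair. Accordingly $\pi(\ww)$ is a product of elements of the types estimated in (I) and (II), coming from distinct parts. It follows that
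\[
d(\pi(\ww))\le\sum_{J\ge0}2^{J+1}\varepsilon_J=1.
\]
\end{enumerate}
This completes the induction.
\end{proof}

The second property is continuity, uniformly in $r$. For a non-empty alternating word $\wa=[x_1]^{e_1}\cdots[x_k]^{e_k}$ and $y\in G$, consider the alternating word
\[
\ww(\wa,y):=[x_1]^{e_1}\cdots[x_{k-1}]^{e_{k-1}}\,[x_k]^{e_k}\,[y]^{-e_k}\,[x_{k-1}]^{-e_{k-1}}\cdots[x_1]^{-e_1},
\]
which represents $1$ when $y=x_k$. Set
\[
A(d,m,\wa):=\limsup_{y\to x_k}\ \sup_r\ \psi^r_{d,m}\big(\ww(\wa,y)\big)\in[0,4k].
\]
For empty $\wa$ we let $\ww(\wa,y)$ be empty and $A(d,m,\wa):=0$.

\begin{proposition}\label{pr:cont}
We have $A(d,m,\wa)=0$ for all $d$, $m$ and $\wa$.
\end{proposition}
\begin{proof}
We use induction on the number $k$ of letters of $\wa$. Let $k\ge1$, and assume the statement for all shorter words and all $(d,m)$.

\begin{enumerate}[(I)]
\item {\bf Comparing a letter with its mirror image.} Consider the vectors \eqref{eq:xi} that compute $\psi^{r+1}_{d,m}(\ww(\wa,y))$. They depend on $r$ and $y$. For $1\le i\le k$ put $i':=2k+1-i$, so that $x_{i'}=x_i$ for $i<k$ and $x_{k'}=y$.

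Let $\wb_i$ be the final segment of $\wa$ starting at position $i$ if $e_i=1$, and at position $i+1$ if $e_i=-1$. By \eqref{eq:bases} and \eqref{eq:theta},
\[
g_i^{-1}g_{i'}=\ww(\wb_i,y),\qquad\theta_s(g_i^{-1}g_{i'})=\ww(\wb_i^s,ys^{-1}).
\]
Now
\[
\|\xi_{i,j}-\xi_{i',j}\|\le\|v_j(x_i)-v_j(x_{i'})\|+\big\|\rho_j(g_i^{-1}g_{i'})v_j(x_i)-v_j(x_i)\big\|.
\]
The first summand does not depend on $r$, and tends to $0$ as $y\to x_k$ because the functions $\chi_j\sqrt{f_{j,s}}$ are continuous and form a locally finite family in $s$. By \eqref{eq:gns}, the square of the second is at most
\[
2\chi_j(x_i)^2\sum_sf_{j,s}(x_i)\ \psi^r_{d_{j,s},m+1}\big(\ww(\wb_i^s,ys^{-1})\big).
\]
This is a finite sum whose coefficients depend on neither $r$ nor $y$. Hence
\begin{equation}\label{eq:mirror}
\limsup_{y\to x_k}\sup_r\|\xi_{i,j}-\xi_{i',j}\|^2\le2\chi_j(x_i)^2\sum_sf_{j,s}(x_i)\,A(d_{j,s},m+1,\wb_i^s).
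\end{equation}
The word $\wb_i$ is shorter than $\wa$ unless $i=1$ and $e_1=1$. Outside that case the right-hand side vanishes, by the induction hypothesis.

\item {\bf A recursive inequality.} If $\kappa(\zeta_{i,J})=\kappa(\zeta_{i',J})$ for $2\le i\le k$, then the random word whose expected length is $L_J(\ww(\wa,y))$ collapses to its two outermost letters. By \eqref{eq:hash}, therefore,
\[
L_J\big(\ww(\wa,y)\big)\le2\min\big(1,\|\zeta_{1,J}-\zeta_{2k,J}\|\big)+2k\sum_{i=2}^k\|\zeta_{i,J}-\zeta_{i',J}\|.
\]
We also have $L_J(\ww(\wa,y))\le2k$, so the tails of the series \eqref{eq:psi} are small uniformly in $r$ and $y$, and we may apply \eqref{eq:mirror} term by term. If $e_1=-1$, this gives $A(d,m,\wa)=0$. If $e_1=1$, it gives
\begin{equation}\label{eq:rec}
A(d,m,\wa)\le\sum_{J\ge0}2^{1-J}\min\bigg(1,\ \lambda_J\Big(2\sum_{j\le J}\alpha_j\Big)^{1/2}\bigg),
\end{equation}
where
\[
\alpha_j:=\chi_j(x_1)^2\sum_sf_{j,s}(x_1)\,A(d_{j,s},m+1,\wa^s).
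\]
So \eqref{eq:rec} holds for either sign. It has two consequences, valid for all $(d,m)$ and all alternating $\wa$ with $k$ letters.
\begin{itemize}
\item If $d(x_1)\le\varepsilon_K/2$, then $\alpha_0=\dots=\alpha_K=0$, and so $A(d,m,\wa)\le2^{1-K}$.
\item If $A(d_{j,s},m+1,\wa^s)\le t$ whenever $f_{j,s}(x_1)>0$, then $A(d,m,\wa)\le\omega(t)$.
\end{itemize}

\item {\bf Conclusion.} Let $B_m\le4k$ be the supremum of $A(d,m,\wa)$ over all $d$ and all alternating $\wa$ with $k$ letters. The second consequence gives
\[
B_m\le\omega(B_{m+1}).
\]
The first letter of $\wa^s$ is $[x_1s^{-1}]^{e_1}$. By \eqref{eq:pou} and the first consequence, we have $A(d_{j,s},m+1,\wa^s)\le2^{1-K_m}$ whenever $f_{j,s}(x_1)>0$. The second consequence thus also gives
\[
B_m\le\omega\big(2^{1-K_m}\big).
\]
For every $M\ge m$, these two inequalities and \eqref{eq:km} yield
\[
B_m\le\omega^{\circ(M-m)}(B_M)\le\omega^{\circ(M-m+1)}\big(2^{1-K_M}\big)\le2^{-M}.
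\]
\end{enumerate}
Letting $M\to\infty$, we obtain $B_m=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:local}]
Choose a continuous seminorm $d$ with $\{d\le1\}\subseteq V$. For each $w\in\bF$ the sequence $\big(\psi^r_{d,0}(w)\big)_r$ is bounded. Let $\psi(w)$ be its limit along a fixed non-principal ultrafilter. Then $\psi$ is a seminorm of negative type. Let $(\rho,\eta)$ be the complexification of the representation attached to it, acting on $\cH$, and put $\sigma(x):=\rho([x])$.

If $\|\rho(w)\eta-\eta\|<\frac12$, then $e^{-\psi(w)}>\frac78$ by \eqref{eq:gns}, so $\psi(w)<\frac14$. It follows that $\psi^r_{d,0}(w)<\frac14$ for arbitrarily large $r$. Since $w$ is represented by an alternating word, Proposition \ref{pr:control} gives $\pi(w)\in V$. This proves \eqref{eq:local}.

For continuity, fix $x\in G$ and $g\in\bF$. Represent $g^{-1}$ by an alternating word ending in a positive letter, and append $[x]^{-1}$ to obtain a word $\wa$. Then $g^{-1}[x]^{-1}[y]g=\ww(\wa,y)$, so
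\[
\|\sigma(y)\rho(g)\eta-\sigma(x)\rho(g)\eta\|^2\le2\psi\big(\ww(\wa,y)\big).
\]
By Proposition \ref{pr:cont}, the right-hand side tends to $0$ as $y\to x$. The vectors $\rho(g)\eta$ span a dense subspace, so $\sigma$ is strongly continuous.

Finally, let $D\subseteq G$ be countable and dense. By the continuity of $\sigma$, the countably many vectors $\rho(w)\eta$, with $w$ a word in the elements of $D$, span a dense subspace of $\cH$.
\end{proof}

\subsection{Quotients, free groups and orbits}\label{subse:conseq}

\begin{theorem}\label{th:cover}
Let $G$ be a Hausdorff topological group.
\begin{enumerate}[(1)]
\item There are a subgroup $\widetilde G\le U(\cH)$, a continuous morphism $q:\widetilde G\to G$ and a continuous map $\sigma:G\to\widetilde G$ with $q\circ\sigma=\id$. In particular, $q$ is open and surjective.
\item If $G$ is Polish, $\widetilde G$ can be chosen to be a closed subgroup of $U(\ell^2)$.
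\end{enumerate}
\end{theorem}
\begin{proof}
Apply Theorem \ref{th:local} to every $V$ in a neighborhood basis at $1$, obtaining triples $(\cH_V,\eta_V,\sigma_V)$. The map $\sigma:=\bigoplus_V\sigma_V$ into the unitary group of $\cH:=\bigoplus_V\cH_V$ is continuous. Let $\widetilde G$ be the group generated by $\sigma(G)$.

If $\sigma(x_1)^{e_1}\cdots\sigma(x_n)^{e_n}=1$, then $x_1^{e_1}\cdots x_n^{e_n}$ belongs to every $V$ and hence equals $1$. The assignment $\sigma(x)\mapsto x$ therefore extends to a morphism $q:\widetilde G\to G$. It is continuous, since by \eqref{eq:local} it maps the identity neighborhood $\{u:\|u\eta_V-\eta_V\|<\frac12\}$ into $V$. It is open, since $q(W)=\sigma^{-1}(W\cdot\ker q)$ for every $W\subseteq\widetilde G$. This proves (1).

If $G$ is Polish, take a countable basis and separable spaces $\cH_V$. After adding a trivial summand if necessary, we have $\cH\cong\ell^2$. Polish groups are complete in their two-sided uniformity, and a continuous morphism from a dense subgroup into such a complete group extends continuously \cite[\S\S 3.6, 4.3]{at}. So $q$ extends to the closure of $\widetilde G$ in $U(\ell^2)$. The map $\sigma$ is still a continuous section of the extension, which proves (2).
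\end{proof}

\begin{corollary}\label{cor:free}
For every Tychonoff space $X$, the group $F(X)$ is unitarily representable.
\end{corollary}
\begin{proof}
Apply Theorem \ref{th:cover} to $G=F(X)$, and extend $\sigma|_X$ to a continuous morphism $\varphi:F(X)\to\widetilde G$. The morphism $q\circ\varphi$ fixes $X$ pointwise, so it is the identity. Having a continuous left inverse, $\varphi$ is a topological embedding.
\end{proof}

For a Polish group $G$, a {\it Polish $G$-space} is a Polish space with a continuous $G$-action. An equivalence relation on $X$ is {\it Borel reducible} to one on $Y$ if it is the preimage of the latter under a Borel map $X\to Y$. An orbit equivalence relation is {\it universal} if the orbit equivalence relations of all Polish $G$-spaces, for all Polish $G$, are Borel reducible to it. Universal ones exist \cite[\S 5.1]{gao}.

\begin{corollary}\label{cor:oer}
Let $G$ be a Polish group. Every Polish $G$-space $X$ is a closed subset of a Polish $U(\ell^2)$-space, each of whose orbits meets $X$ in exactly one $G$-orbit. In particular, $U(\ell^2)$ induces a universal orbit equivalence relation.
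\end{corollary}
\begin{proof}
Let the closed subgroup $\widetilde G\le U(\ell^2)$ of Theorem \ref{th:cover} act on $X$ through $q$. Its orbits are those of $G$. The Mackey--Hjorth theorem \cite[\S 3.5]{gao} states that for a closed subgroup $P$ of a Polish group $Q$, every Polish $P$-space is a closed subset of a Polish $Q$-space, each of whose orbits meets it in exactly one $P$-orbit. This gives the first claim. The inclusion of $X$ is then a Borel reduction, so the second claim follows by choosing $X$ with universal orbit equivalence relation.
\end{proof}

\section{(Multi-)pushouts of compact groups}\label{se:push}

Throughout this section $H\le G_i$, $i\in I$, is a non-empty family of compact-group embeddings, with no countability or metrizability assumptions. We equip $\Gamma=\coprod_HG_i$ with its final topology. A morphism from $\Gamma$ to a topological group is continuous as soon as its restrictions to the $G_i$ are. Every $\gamma\in\Gamma\setminus H$ can be written as
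\begin{equation}\label{eq:reduced}
\gamma=g_1\cdots g_n,\qquad n\ge1,\quad g_k\in G_{i_k}\setminus H,\quad i_k\ne i_{k+1}.
\end{equation}

\subsection{The final topology}\label{subse:final}

\begin{theorem}\label{th:push}
The topological group $\Gamma$ is unitarily representable.
\end{theorem}

This includes the assertion that $\Gamma$ is Hausdorff, which for two factors is due to Katz and Morris \cite{km}. Unlike $F(X)$, the group $\Gamma$ has no evident reason to lift through the morphism of Theorem \ref{th:cover}. We will lift it to a cocycle instead, over the following action.

\begin{lemma}\label{le:action}
There are a compact Hausdorff space $Z$, a fully supported Radon probability measure $\mu$ on it, and a right action of the abstract group $\Gamma$ on $Z$ by $\mu$-preserving homeomorphisms, such that
\begin{enumerate}[(a)]
\item the resulting representation of each $G_i$ on $L^2(Z,\mu)$ is continuous;
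\item there are continuous maps $p:Z\to H$ and $p_i:Z\to G_i$ with $p(zh)=p(z)h$ for $h\in H$ and $p_i(zg)=p_i(z)g$ for $g\in G_i$.
\end{enumerate}
\end{lemma}
\begin{proof}
Compact groups and their homogeneous spaces carry their invariant probability measures. Let $Y_i$ be the Gelfand spectrum of $L^\infty(G_i/H)$, with the Radon measure representing the integral. The inclusion $C(G_i/H)\subseteq C(Y_i)$ has $L^2$-dense image, and corresponds to a continuous measure-preserving map $Y_i\to G_i/H$.

The space $Y_i$ is extremally disconnected. By Gleason's theorem \cite{gle}, continuous maps out of it lift through continuous surjections of compact Hausdorff spaces. We thus have a continuous lift $t_i:Y_i\to G_i$. The map
\[
Y_i\times H\to G_i,\qquad(y,h)\mapsto t_i(y)h
\]
preserves measure and commutes with right $H$-translations. It identifies $L^\infty(G_i)$ with a von Neumann subalgebra of $L^\infty(Y_i\times H)$. That subalgebra contains $C(G_i/H)$, hence $C(Y_i)$, and it also contains $C(G_i)$. These functions separate the points of $Y_i\times H$, so by Stone--Weierstrass the subalgebra is all of $L^\infty(Y_i\times H)$.

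Now form the von Neumann tensor product
\[
\cA:=L^\infty(H)\otimes\bigotimes_{i\in I}L^\infty(Y_i)
\]
with respect to the given probability measures. For each $i$ we have just obtained an identification
\[
\cA\cong L^\infty(G_i)\otimes\bigotimes_{j\ne i}L^\infty(Y_j).
\]
Let $G_i$ act by right translation on the first factor. On $H$, each of these actions is right translation on the factor $L^\infty(H)$. They therefore combine into an action of $\Gamma$ on $\cA$ preserving the product state.

Let $Z$ be the spectrum of $\cA$ and $\mu$ the measure representing that faithful state. The representation of $G_i$ on $L^2(Z,\mu)$ is a multiple of the regular one, which gives (a). The equivariant inclusions of $C(H)$ and $C(G_i)$ into $\cA$ give (b).
\end{proof}

\begin{lemma}\label{le:twist}
Let $U\le U(\cH)$ be a subgroup, and $b_i:Z\to U$ continuous maps such that $b_i(z)^{-1}b_i(zh)$ is independent of $i$ for $z\in Z$ and $h\in H$. There is a map $c:Z\times\Gamma\to U$, continuous in its first variable, with
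\[
c(z,\gamma\gamma')=c(z,\gamma)\,c(z\gamma,\gamma'),\qquad c(z,g)=b_i(z)^{-1}b_i(zg)\ \text{ for }g\in G_i.
\]
Moreover, there is a continuous unitary representation $R$ of $\Gamma$ on $L^2(Z,\mu)\otimes\cH$ with
\begin{equation}\label{eq:twist}
\|R(\gamma)(1\otimes\xi)-1\otimes\xi\|^2=\int_Z\|c(z,\gamma)\xi-\xi\|^2\,\mathrm d\mu(z),\qquad\xi\in\cH.
\end{equation}
\end{lemma}
\begin{proof}
Let $\Gamma$ act on the group $C(Z,U)$ by $(\gamma\cdot b)(z):=b(z\gamma)$. The morphisms
\[
G_i\to C(Z,U)\rtimes\Gamma,\qquad g\mapsto b_i^{-1}\,g\,b_i
\]
agree on $H$ by hypothesis. They extend to a morphism $\gamma\mapsto c(\cdot,\gamma)\,\gamma$ on $\Gamma$, and this defines $c$.

The space $L^2(Z,\mu)\otimes\cH$ is the completion of $C(Z,\cH)$, on which we set
\[
(R(\gamma)f)(z):=c(z,\gamma)f(z\gamma).
\]
This is a unitary representation satisfying \eqref{eq:twist}. Its restriction to $G_i$ is conjugate, by the unitary of multiplication by $b_i$, to a multiple of the representation in Lemma \ref{le:action} (a). So $R$ is continuous on each $G_i$, and hence on $\Gamma$.
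\end{proof}

\begin{proof}[Proof of Theorem \ref{th:push}]
We apply Lemma \ref{le:twist} twice.
\begin{enumerate}[(I)]
\item {\bf $\Gamma$ is Hausdorff.} It is enough to show that continuous unitary representations separate its points. Non-trivial elements of $H$ act non-trivially on $L^2(Z,\mu)$, because of the map $p$.

Consider, then, an element $\gamma$ as in \eqref{eq:reduced}. Let $X$ be the topological disjoint union of the spaces $G_i/H$, and regard $U:=F(X)$ as a subgroup of some $U(\cH)$ by Corollary \ref{cor:free}. The maps $b_i(z):=p_i(z)H\in X\subset U$ are continuous and $H$-invariant, so Lemma \ref{le:twist} applies. With $a_k:=p_{i_k}(zg_1\cdots g_{k-1})\in G_{i_k}$, we have
\[
c(z,\gamma)=\prod_{k=1}^n(a_kH)^{-1}(a_kg_kH).
\]
This is a non-empty reduced word in $X$, because $g_k\notin H$ and $i_k\ne i_{k+1}$. Thus $c(z,\gamma)\ne1$. Since $\mu$ has full support and the integrand in \eqref{eq:twist} is continuous, $R(\gamma)\ne1$.

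\item {\bf Recovering the topology.} We may now apply Theorem \ref{th:cover} to $\Gamma$. It provides $U\le U(\cH)$ and a continuous morphism $q:U\to\Gamma$ with a continuous section $\sigma$. Set
\[
b_i(z):=\sigma\big(p_i(z)p(z)^{-1}\big)\ \sigma\big(p(z)\big).
\]
The first factor is $H$-invariant, so $b_i(z)^{-1}b_i(zh)=\sigma(p(z))^{-1}\sigma(p(z)h)$ is independent of $i$. Let $c$ and $R$ be given by Lemma \ref{le:twist}. From $q\circ b_i=p_i$ we get $q(c(z,g))=g$ for $g\in G_i$, and hence
\[
q(c(z,\gamma))=\gamma\quad\text{for all }z\in Z,\ \gamma\in\Gamma.
\]
Let $V$ be an identity neighborhood in $\Gamma$. As $q$ is continuous, there are $\xi_1,\dots,\xi_l\in\cH$ such that $\sum_a\|u\xi_a-\xi_a\|^2<1$ implies $q(u)\in V$ for $u\in U$. Suppose that
\[
\sum_a\|R(\gamma)(1\otimes\xi_a)-1\otimes\xi_a\|^2<1.
\]
By \eqref{eq:twist}, some $z$ satisfies $\sum_a\|c(z,\gamma)\xi_a-\xi_a\|^2<1$. Therefore $\gamma=q(c(z,\gamma))\in V$.
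\end{enumerate}
The continuous representation $R$ thus induces the topology of the Hausdorff group $\Gamma$, so it is a topological embedding.
\end{proof}

\subsection{Finite-dimensional representations}\label{subse:fd}

We close by determining when finite-dimensional representations suffice to separate points. The rank-one deformation in the proof is adapted from \cite[\S 2]{dt}, where unipotent conjugations of this kind are used to prove that certain amalgams are linear.

\begin{theorem}\label{th:sound}
The family $H\le G_i$ is algebraically sound if and only if it is coherently embeddable.
\end{theorem}
\begin{proof}
If the family is sound, the $G_i$ embed coherently in the Bohr compactification of $\Gamma$, as observed in \cite{chi}. Conversely, suppose that $H\le G_i\le K$ for one compact group $K$. Finite-dimensional representations of $K$ separate the points of $H$, so we need only consider an element $\gamma$ as in \eqref{eq:reduced}.

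By the Peter--Weyl theorem on $K/H$, each $g_k$ moves an $H$-fixed vector in some finite-dimensional unitary representation of $K$. Taking a direct sum, we obtain one such representation $W$ and an $H$-fixed unit vector $v\in W$ with $\langle g_kv,v\rangle\ne1$ for all $k$. Let $K$ act on $W\oplus\bC$, trivially on the second summand, and define
\[
P(\xi,a):=\big(\langle\xi,v\rangle-a\big)\,(v,1).
\]
The operator $P$ belongs to the commutant $C$ of $H$. It satisfies $PgP=(\langle gv,v\rangle-1)P$ for $g\in K$, and in particular $P^2=0$.

Let $I_0:=\{i_1,\dots,i_n\}$. For a tuple $u=(u_i)_{i\in I_0}$ of invertible elements of $C$, put
\[
\gamma(u):=\prod_{k=1}^nu_{i_k}\,g_k\,u_{i_k}^{-1}.
\]
Take $u_i=1+tc_iP$, for distinct non-zero scalars $c_i$. Then $\gamma(u)$ is a polynomial in $t$, whose coefficient of $t^{n+1}$ is a non-zero multiple of $Pg_1Pg_2\cdots Pg_nP\ne0$. So the regular map $u\mapsto\gamma(u)$ is not identically $1$.

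The group $C^\times$ is a product of complex general linear groups, in which the unitary elements are Zariski dense. Hence $\gamma(u)\ne1$ for some tuple of unitaries. Set $u_i:=1$ for $i\notin I_0$. The unitary representations $g\mapsto u_igu_i^{-1}$ of the $G_i$ agree on $H$, and define a continuous finite-dimensional unitary representation of $\Gamma$ in which $\gamma$ acts non-trivially.
\end{proof}

\begin{remark}
Thom \cite{thom}, answering cases of a question of Bergman, proved that every pair of compact-group embeddings of $S^1$, $SU(2)$ or $SO(3)$ is coherently embeddable. By induction and Theorem \ref{th:sound}, every finite family of embeddings of one of these three groups is algebraically sound.
\end{remark}

\end{document}
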